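\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\II}{\mathrm{I\kern-0.5ptI}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Ob}{\overline{\Omega}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\trace}{trace}

\title{Flux and rigidity of embedded CMC surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complete embedded surface in $\R^3$ with non-zero constant mean curvature and bounded curvature has non-zero flux unless it is a sphere. It is also rigid, which settles a conjecture of Meeks--Tinaglia for these surfaces, whatever their genus or area growth. For closed embedded surfaces, we prove a period inequality for the retraction form and deduce that, spheres apart, the moment class of a CMC surface in $S^3$ is non-zero.
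\end{abstract}
\maketitle

\section{Introduction}

This paper takes up two questions about complete embedded surfaces of constant mean curvature (CMC) in $\R^3$. One concerns a conservation law and the other isometric immersions.

The conservation law is that of Korevaar--Kusner--Solomon \cite{KKS}. If $x\colon\Sigma\to\R^3$ has unit normal $N$ and constant mean curvature $H$, then the \emph{flux form} \cite{MPT}
\[
\phi=\dd x\times(N+Hx)
\]
is closed. Its period on a cycle, the \emph{flux}, is the force that surface tension and pressure transmit across that cycle. The first question is whether an embedded surface which is not simply connected must have some non-zero flux. For $H=0$ this is the zero flux conjecture of Meeks, see \cite[\S5.2]{MPR}. For $H\neq0$, it is known for properly embedded surfaces of finite topology, whose ends are asymptotically Delaunay \cite{KKS}. Smyth--Tinaglia \cite{ST} ask whether force and torque can both vanish on a CMC surface that is not simply connected.

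For the second question, call $x$ \emph{rigid} if every isometric immersion of $\Sigma$ in $\R^3$ with constant mean curvature $\pm H$ is congruent to $x$. Following work of Choi--Meeks--White \cite{CMW} on minimal surfaces, Meeks--Tinaglia \cite{MTrig} conjectured that the helicoid is the only complete embedded CMC surface that fails to be rigid. For $H\neq0$, they proved this for surfaces of bounded curvature that have finite genus, or whose area or genus grows slowly enough. Their method is to find a Delaunay surface among the limits of translates of $\Sigma$. A triply periodic surface has no such limit.

Our starting point is an observation of Burstall--Carberry--Hertrich-Jeromin--Pedit \cite{BCHP}. In dimension three there is an invariant isomorphism $S$ between the algebra of Killing fields and its dual, and $S$ matches flux and torque with the periods of the \emph{retraction form} of isothermic surface theory. We use $S$ to read flux as holonomy: the flux vanishes exactly when a certain field of Killing vectors along $\Sigma$ is single-valued. If $\Sigma$ is embedded, this field extends, with bounds, over the mean convex side. The extension supplies a substitute for Minkowski's formula, which is otherwise unavailable on a non-compact surface.

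Here are the results. Let $\Sigma\subset\R^3$ be a complete, connected, embedded CMC surface with $H\neq0$ and bounded curvature. Then
\begin{enumerate}
\item \emph{$\Sigma$ has non-zero flux, unless it is a round sphere.}
\item \emph{$\Sigma$ is rigid.}
\end{enumerate}
There is no condition on genus, ends or growth. In particular, all periodic surfaces are covered. In (1), the curvature bound may be traded for a bound on the area in unit balls. The same reading of $S$ gives a Riemann bilinear relation, with a sign, for closed embedded isothermic surfaces, and so:
\begin{enumerate}
\item[(3)] \emph{A closed embedded CMC surface in $S^3$ has non-zero moment class, unless it is a round sphere.}
\end{enumerate}
We do not settle the two conjectures in full: the minimal case and the general case of unbounded curvature are not proved here.

The paper runs as follows. Section~\ref{sec:hol} turns flux into holonomy and Section~\ref{sec:side} studies the mean convex side. We prove (1) in Section~\ref{sec:flux} and (2) in Section~\ref{sec:rigid}. The closing steps there adapt two arguments for closed surfaces: the Montiel--Ros proof of Alexandrov's theorem \cite{MR} and the congruence theorem of Ros \cite{Ros}. Section~\ref{sec:closed} contains the period inequality and (3).

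\section{Flux as holonomy}\label{sec:hol}

Let $\g$ be the Lie algebra of Killing fields of $\R^3$. Each $Y\in\g$ has a rotation vector $\rot Y\in\R^3$ with
\[
Y(z)=Y(p)+\rot Y\times(z-p).
\]
Set
\[
S(Y,Z)=\ip{\rot Y,Z(p)}+\ip{\rot Z,Y(p)}.
\]
This is independent of $p$ and is a non-degenerate symmetric bilinear form on $\g$. Up to sign, it is the flat case of the form in \cite[\S4.2]{BCHP}.

Let $x\colon\Sigma\to\R^3$ be an immersed surface with unit normal $N$, shape operator $A=-\dd N$ and complex structure $J=N\times{}$. We identify $T\Sigma$ with its image under $\dd x$. Let $q$ be a holomorphic quadratic differential and view $Q=2\operatorname{Re}q$ as a trace-free symmetric endomorphism of $T\Sigma$. Then $(x,q)$ is \emph{globally isothermic} if $Q$ commutes with $A$. In this case the retraction form
\[
\eta_Y(U)=\ip{QU,Y\circ x}
\]
is closed for each conformal vector field $Y$ \cite[Proposition~3.1]{BCHP}. Both notions are conformally invariant.

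We restrict $\eta$ to $\g$ and use $S$ to make it $\g$-valued.

\begin{defn}
Let $\theta\in\Omega^1_\Sigma\otimes\g$ be given by
\begin{equation}\label{eq:theta}
\theta_p(U)(z)=QU\times(z-x(p)).
\end{equation}
\end{defn}

Thus $S(\theta,Y)=\eta_Y$, for all $Y\in\g$, and so $\theta$ is closed.

Now suppose that $H=\frac12\trace A$ is constant. Then $x$ is globally isothermic with $Q=A_0=A-H$. Setting $\lambda=N+Hx$, we have $\dd\lambda=-A_0$ and so, for fixed $z$,
\[
\theta(z)=\phi-\dd\bigl(\lambda\times(z-x)\bigr).
\]
The periods of $\theta$ are therefore the translations by the fluxes. If these vanish, we choose $X\colon\Sigma\to\R^3$ with $\dd X=-\phi$, put $\kappa_p(z)=X(p)+\lambda(p)\times(z-x(p))$ and arrive at:

\begin{prop}\label{prop:kappa}
Let $x$ be a CMC immersion with zero flux. Then there is $\kappa\colon\Sigma\to\g$ with
\[
\dd\kappa=-\theta,\qquad\rot\kappa=\lambda.
\]
Moreover, $X(p)=\kappa_p(x(p))$ satisfies $\dd X=\lambda\times\dd x$.
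\end{prop}

\begin{rem}
Here $X$ is an infinitesimal isometric deformation of $x$ in the direction of its associate family. Both $X$ and $\lambda$ may be very large. By contrast, \eqref{eq:theta} shows that $\dd\kappa$, evaluated near $x(p)$, is controlled by the curvature alone. That is the reason to work with $\kappa$.
\end{rem}

\section{The mean convex side}\label{sec:side}

Let $\Sigma\subset\R^3$ be a complete, connected, embedded CMC surface with $H\neq0$. A theorem of Meeks--Tinaglia \cite{MTgeo} says that, if $\Sigma$ has positive injectivity radius, then $A$ is bounded and $\Sigma$ is properly embedded. Conversely, a bound on $A$ makes the injectivity radius positive. So the two hypotheses are equivalent and both imply properness.

Throughout this section, then, $\Sigma$ is connected and properly embedded with $H=1$ and $|A|\leq\Lambda$. The principal curvatures are $1\pm a$, where $a\geq0$. Constants $C,c>0$ depend only on $\Sigma$.

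Let $\Omega$ be the component of $\R^3\setminus\Sigma$ into which $N$ points. For $z\in\Ob$, let $\rho(z)$ be the distance to $\Sigma$ and $\pi(z)\in\Sigma$ a nearest point, chosen measurably. The open ball of radius $\rho(z)$ about $z$ lies in $\Omega$ and touches $\Sigma$ at $p=\pi(z)$, so that
\begin{equation}\label{eq:inradius}
z=p+\rho(z)N(p),\qquad\rho(z)\leq\frac1{1+a(p)}\leq1.
\end{equation}
Write $d_\Sigma$ and $d_\Omega$ for the path metrics of $\Sigma$ and $\Ob$, and $D_r(p)$ for the $d_\Sigma$-disc of radius $r$ about $p$.

\subsection{Chords and arcs}

Each $p\in\Sigma$ is the centre of a piece of $\Sigma$ which is a graph over a disc of fixed radius in $T_p\Sigma$. By elliptic regularity, these graphs have uniformly bounded derivatives of every order. After translation, any sequence of them has a subsequence converging smoothly to a graph of mean curvature $1$.

We need one observation about such a graph $G\subset\Sigma$.
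\begin{itemize}
\item[($*$)] If a path in $\Ob$ stays in the cylinder over $G$ and runs from a point of $G$ to a point strictly above $G$, then $N$ points upwards on $G$.
\end{itemize}
Indeed, just after its last visit to $G$ the path lies in $\Ob$ and immediately above $G$.

The next lemma is a quantitative form of the fact that such a region has connected boundary, c.f.\ \cite{RR,MTdyn}. The proof carries out Frankel's argument \cite{Fra} at infinity.

\begin{lem}\label{lem:chord}
For sequences $p_n,q_n\in\Sigma$:
\begin{enumerate}
\item if $d_\Omega(p_n,q_n)\to0$ then $d_\Sigma(p_n,q_n)\to0$;
\item if $d_\Omega(p_n,q_n)$ is bounded then so is $d_\Sigma(p_n,q_n)$.
\end{enumerate}
\end{lem}

\begin{proof}
We pass to subsequences without comment.

Suppose that Item (1) fails. Then small graphs of a fixed size about $p_n$ and $q_n$ are disjoint. Translate $p_n$ to $0$ and take limits. The limit graphs meet at $0$ and are tangent there, since a transverse intersection would persist. So, over a fixed horizontal disc, $p_n$ and $q_n$ lie on the graphs of functions $f_n<g_n$. By ($*$), $N$ points up on the first and down on the second. The limits satisfy $f\leq g$, vanish to first order at $0$, and have $\Delta f(0)=2$ and $\Delta g(0)=-2$. This is impossible.

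For Item (2), let $2R$ be the supremum of those $r$ for which $d_\Sigma$ is bounded on $\{d_\Omega\leq r\}$. By Item (1), $R>0$, and we suppose that $R<\infty$. Call a sequence of pairs of points of $\Sigma$ \emph{short} if $\limsup d_\Omega<2R$ along it. Thus $d_\Sigma$ is bounded along short sequences, while there are $p_n,q_n$ with
\[
d_\Omega(p_n,q_n)\to2R,\qquad d_\Sigma(p_n,q_n)\to\infty.
\]
Join $p_n$ to $q_n$ by a path in $\Ob$ of length $2R+o(1)$, with midpoint $m_n$. Then $\rho(m_n)\to R$, for otherwise both $(p_n,\pi(m_n))$ and $(\pi(m_n),q_n)$ would be short.

Translate $m_n$ to $0$ and let $B_n\subset\Omega$ be the open ball of radius $\rho(m_n)$ about it. Each half of the path uses up length $R-o(1)$ before leaving $B_n$. Hence $p_n$ and $q_n$ are joined to $\partial B_n$ by paths in $\Ob$ of length $o(1)$. Since $B_n$ is convex and $d_\Omega(p_n,q_n)\to2R$, the limits of $p_n$ and $q_n$ are antipodal. We take them to be $-Re_3$ and $Re_3$.

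The limit graphs at these points avoid the open ball of radius $R$. They therefore have the form $x_3=-R+f$ and $x_3=R-g$, with $f,g$ vanishing to first order at $0$. By ($*$), $\Delta f(0)=\Delta g(0)=2$, so that there are arbitrarily small horizontal $v$ with
\[
f(v)+g(v)>0.
\]
Fix such a $v$. Travel vertically from $(v,0)\in B_n$, downwards and upwards, until first meeting $\Sigma$ at $s_n$ and $t_n$. The segment from $s_n$ to $t_n$ lies in $\Ob$ and has length at most $2R-f(v)-g(v)+o(1)$, so $(s_n,t_n)$ is short. Moreover, we can travel from $s_n$ up to $B_n$, across $B_n$ and then out to $p_n$ along a path in $\Ob$ of length $O(|v|)+o(1)$. Thus, for $v$ small, $(p_n,s_n)$ is short and so, similarly, is $(t_n,q_n)$. It follows that $d_\Sigma(p_n,q_n)$ is bounded, a contradiction.
\end{proof}

Item (1) recovers the one-sided regular neighbourhood of \cite{MTnbd}:

\begin{cor}\label{cor:collar}
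There is $0<\tau\leq1/(2\Lambda)$ for which $E(p,t)=p+tN(p)$ is a diffeomorphism from $\Sigma\times[0,\tau)$ onto $\{z\in\Ob\mid\rho(z)<\tau\}$, with inverse $(\pi,\rho)$. The area of $\Sigma$ in unit balls is uniformly bounded.
\end{cor}

\begin{proof}
There is $\delta>0$ such that $E$ injects on each $D_\delta(p)\times[0,\delta)$. Take $\tau\leq\min\{\delta,1/(2\Lambda)\}$ so small that $d_\Omega<2\tau$ implies $d_\Sigma<\delta$. Then a point of $\Ob$ is the end of at most one normal segment of length less than $\tau$ that lies in $\Ob$. By \eqref{eq:inradius}, a point with $\rho<\tau$ is the end of one such segment. Conversely, uniqueness gives $\rho(E(p,t))=t$ for as long as $t<\tau$ and the segment stays in $\Omega$, so it cannot return to $\Sigma$ before time $\tau$. Finally, the Jacobian of $E$ is at least $\frac14$ on $\Sigma\times[0,\tau)$, which bounds area by volume.
\end{proof}

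Item (2) lets us extend functions from $\Sigma$ to $\Ob$ using only intrinsically local information.

\begin{prop}\label{prop:ext}
There are $L>0$ and a linear map $f\mapsto\tilde f$ from $C^\infty(\Sigma)$ to $C^\infty(\Ob)$ such that $\tilde f|_\Sigma=f$, $\tilde1=1$ and
\begin{equation}\label{eq:ext}
|\nabla^k\tilde f(z)|\leq C_k\|f\|_{C^k(D_L(\pi(z)))},
\end{equation}
for all $z\in\Ob$ and $k\geq0$.
\end{prop}

\begin{proof}
Let $\psi$ be a mollifier supported in the ball of radius $\tau/4$. Let $\zeta$ be a smooth function with $\zeta=1$ on $[0,\tau/3]$ and $\zeta=0$ on $[2\tau/3,\infty)$. Set
\[
\tilde f=\zeta(\rho)\,f\circ\pi+(1-\zeta(\rho))\,\psi*(f\circ\pi).
\]
On the collar of Corollary~\ref{cor:collar}, $\pi$ and $\rho$ are smooth with bounded derivatives, which takes care of the first summand. The second, at $z$, involves only the values $f(\pi(z'))$ with $|z'-z|\leq\tau/4<\rho(z)$. For such $z'$, \eqref{eq:inradius} gives $d_\Omega(\pi(z'),\pi(z))\leq3$. By Lemma~\ref{lem:chord}, $d_\Sigma(\pi(z'),\pi(z))$ is then less than a fixed $L$.
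\end{proof}

We apply this componentwise to vector-valued functions. Since constants are preserved, we may subtract any constant from $f$ on the right of \eqref{eq:ext} when $k\geq1$.

\subsection{Averages}

For $0<\varepsilon\leq1$, we use the weight
\[
\chi(z)=\exp\bigl(-\varepsilon\sqrt{1+|z|^2}\bigr),\qquad|\nabla\chi|\leq\varepsilon\chi.
\]
By Corollary~\ref{cor:collar}, $\chi$ is integrable over $\Sigma$ as well as over $\Omega$. Hence the divergence theorem, on $\Omega$ or on $\Sigma$, applies to $\chi$ times any bounded smooth vector field with bounded divergence.

Our first estimate is the Heintze--Karcher inequality, proved as in \cite{MR} but with the weight inserted and the deficit retained.

\begin{lem}\label{lem:HK}
We have
\[
3\int_\Omega\chi\leq e^{\varepsilon}\int_\Sigma\chi\Bigl(1-\frac{a^2}{(1+a)^2}\Bigr).
\]
\end{lem}

\begin{proof}
By \eqref{eq:inradius}, the set $\{0<t\leq1/(1+a)\}$ covers $\Omega$ under $E$. On this set $\chi(E(p,t))\leq e^\varepsilon\chi(p)$, and $E$ has Jacobian $(1-t)^2-t^2a^2\geq0$. Finally,
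\[
3\int_0^{1/(1+a)}\bigl((1-t)^2-t^2a^2\bigr)\,\dd t=1-\frac{a^2}{(1+a)^2}.\qedhere
\]
\end{proof}

The second says that only a sphere can be umbilic on average.

\begin{lem}\label{lem:umb}
If $\Sigma$ is not a round sphere, there is $c>0$, independent of $\varepsilon$, with
\[
\int_\Sigma\chi a^2\geq c\int_\Sigma\chi.
\]
\end{lem}

\begin{proof}
Suppose that $a^2\leq\frac34$ on some $D_7(p)$. The Gauss curvature $1-a^2$ is at least $\frac14$ there, so no geodesic from $p$ minimises beyond length $2\pi$. Then $\Sigma$ is compact with positive curvature, and so is round by Hopf's theorem.

Hence every $D_7(p)$ contains a point where $a^2>\frac34$. As $a^2$ has bounded gradient, $\int_{D_8(p)}a^2\geq c$ for all $p$. Multiply by $\chi(p)$, integrate over $p$ and exchange the integrals. The result follows because the discs $D_8$ have bounded area and $\chi$ varies on each by a bounded factor.
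\end{proof}

\section{Embedded surfaces have flux}\label{sec:flux}

\subsection{A substitute for Minkowski's formula}

We keep the setting of Section~\ref{sec:side}.

\begin{prop}\label{prop:B}
If $\Sigma$ has zero flux, there is a \emph{bounded} smooth vector field $B$ on $\Ob$ with
\[
\Div B=-3\ \text{ on $\Omega$},\qquad\ip{B,N}=1\ \text{ on $\Sigma$}.
\]
\end{prop}

\begin{proof}
Take $\kappa$ from Proposition~\ref{prop:kappa} and extend it to $\tilde\kappa\colon\Ob\to\g$ by Proposition~\ref{prop:ext}. Define vector fields on $\Ob$ by
\[
Z(z)=\tilde\kappa_z(z),\qquad B(z)=\tfrac12\curl Z(z)-z.
\]
Certainly $\Div B=-3$. On $\Sigma$ we have $Z=X$. So, for an orthonormal tangent frame with $e_1\times e_2=N$,
\[
\ip{\curl Z,N}=\ip{\dd X(e_1),e_2}-\ip{\dd X(e_2),e_1}=2\ip{\lambda,N}.
\]
Since $\lambda=N+x$, this gives $\ip{B,N}=1$.

It remains to bound $B$. The extension commutes with linear maps on $\g$, so that $\rot\tilde\kappa=\tilde\lambda$. Thus, with $e_1,e_2,e_3$ now the standard basis,
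\[
B(z)=\bigl(\tilde\lambda(z)-z\bigr)+\tfrac12\sum_{i=1}^3e_i\times(\partial_i\tilde\kappa)_z(z).
\]
Fix $z$. On $D_L(\pi(z))$ we have $|x-z|\leq L+1$ and so $|\lambda-z|\leq L+2$. Now \eqref{eq:ext}, applied to $\lambda-z$, bounds the first term.

For the second term, consider $f(p)=\kappa_p(z)$ with $z$ still fixed. By \eqref{eq:theta},
\[
\dd f(U)=-A_0U\times(z-x),
\]
which is bounded on $D_L(\pi(z))$ independently of $z$. So $f-f(\pi(z))$ is bounded in $C^1$ on that disc, and \eqref{eq:ext} bounds $\partial_i\tilde f(z)=(\partial_i\tilde\kappa)_z(z)$.
\end{proof}

Suppose, then, that $\Sigma$ has zero flux. Recalling that $N$ points into $\Omega$, the divergence theorem gives
\[
\int_\Sigma\chi=3\int_\Omega\chi-\int_\Omega\ip{\nabla\chi,B}\leq(3+C\varepsilon)\int_\Omega\chi.
\]
If $\Sigma$ is not a sphere, then Lemmas~\ref{lem:HK} and~\ref{lem:umb}, together with $1+a\leq\Lambda$, turn this into
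\[
1\leq(1+C\varepsilon)\,e^\varepsilon\,(1-c),
\]
with $c>0$ independent of $\varepsilon$. This is false for small $\varepsilon$. We have proved:

\begin{thm}\label{thm:flux}
Let $\Sigma\subset\R^3$ be a complete, connected, embedded surface of constant mean curvature $H\neq0$ and bounded curvature. If $\Sigma$ has zero flux then it is a round sphere.
\end{thm}

\begin{rem}
The theorem fails for immersions, as the universal cover of a cylinder shows. It fails for hypersurfaces of $\R^4$, since $S^1\times\R^2$ has no $2$-cycles on which flux could be non-zero. It also fails for $H=0$, because of the helicoid, which violates Lemma~\ref{lem:chord}(2).
\end{rem}

\subsection{Application: surfaces of bounded local area}

In the absence of flux, a bound on area forces a bound on curvature.

\begin{cor}\label{cor:area}
Let $\Sigma\subset\R^3$ be a connected, properly embedded CMC surface with $H\neq0$ whose area in unit balls is uniformly bounded. If $\Sigma$ has zero flux then it is a round sphere.
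\end{cor}

\begin{proof}
By Theorem~\ref{thm:flux}, it suffices to bound $A$. If $A$ is unbounded, rescale at points of almost maximal curvature and take a pointed intrinsic limit. We get a complete, connected, non-flat minimal immersion $y\colon M\to\R^3$ of bounded curvature without transverse self-intersections. Loops in $M$ are limits of loops in the rescaled surfaces, so $y$ has zero flux. By the monotonicity formula, the preimage under $y$ of any ball of radius $R$ has area at most $CR^2$. With the curvature bound, this makes $y$ proper.

As the flux vanishes, $y$ is the real part of a holomorphic immersion $F\colon M\to\C^3$. This too is proper with quadratic area growth. By Stoll's theorem \cite{Sto}, a closed analytic curve in $\C^3$ with quadratic area growth is algebraic. So $M$ finitely covers the normalisation of an algebraic curve and $y$ has finite total curvature.

By the maximum principle, $y$ is a finite cover of an embedded surface. The ends of that surface are parallel, and each is asymptotic to a plane or a half-catenoid \cite{Sch}. A catenoidal end has non-zero flux, so all ends are planar. The height function is then a bounded harmonic function on a finitely punctured compact Riemann surface, and so is constant. Thus $y$ is flat, a contradiction.
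\end{proof}

\section{Rigidity}\label{sec:rigid}

The field $X$ of Section~\ref{sec:hol} is an infinitesimal isometric deformation. We now treat finite ones by the same plan: extend over $\Omega$, then average. The part of Minkowski's formula is played by Reilly's \cite{Rei}, applied to a harmonic extension as in \cite{Ros}.

Let $\Sigma$ be as in Section~\ref{sec:side} and let $y\colon\Sigma\to\R^3$ be an isometric immersion of constant mean curvature $\pm1$. Choose its unit normal $N_y$ so that $\Delta_\Sigma y=2N_y$, and let $\II_y$ be its second fundamental form. The Hopf differentials of $x$ and $y$ are holomorphic and, by the Gauss equation, have equal modulus. They therefore differ by a constant factor $e^{i\vartheta}$ and
\begin{equation}\label{eq:hopf}
|\II_y-\II|^2=2\,|e^{i\vartheta}-1|^2a^2.
\end{equation}
In particular, all derivatives of $y$ of positive order are bounded.

\begin{lem}\label{lem:harm}
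There is a harmonic map $u\colon\Ob\to\R^3$ with $u|_\Sigma=y$ and with $\nabla u$, $\nabla^2u$, $\nabla^3u$ bounded.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:ext}, all derivatives of $\tilde y$ of positive order are bounded. Let $f$ be a component of $\tilde y$ and choose $m$ with $\sup|\Delta f|<2m$. On the intersection of $\Omega$ with a large ball, solve $\Delta w=-\Delta f$ with zero boundary values. We claim that $|w|\leq m\rho$.

If $w\leq m\rho$ fails, then $w-m\rho$ has an interior maximum at some $z$. Put $p=\pi(z)$ and $N=N(p)$. For $p'\in\Sigma$ near $p$ and $t$ near $0$, we have $\rho(z+p'-p)\leq\rho(z)$ and $\rho(z+tN)\leq\rho(z)+t$. Hence
\[
w(z+p'-p)\leq w(z),\qquad w(z+tN)\leq w(z)+mt.
\]
The second inequality gives $\partial_Nw=m$ and $\partial_N^2w\leq0$ at $z$. Since $\Delta_\Sigma x=2N$, the first then gives $\trace_{T_p\Sigma}\nabla^2w+2m\leq0$. Thus $\Delta w(z)\leq-2m$, contrary to the choice of $m$. The same argument applies to $-w$.

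So $|w|\leq m$, whatever the ball. By Corollary~\ref{cor:collar}, the interior and boundary Schauder estimates hold uniformly on $\Ob$. Letting the ball exhaust $\R^3$, we obtain a limit $w$ which vanishes on $\Sigma$ and has bounded derivatives. We take $f+w$ as the corresponding component of $u$.
\end{proof}

Along $\Sigma$, define $\xi=\partial_Nu-N_y$. For tangent vectors $U,V$ we have
\begin{align}
\nabla^2u(U,V)&=(\II_y-\II)(U,V)\,N_y-\II(U,V)\,\xi,\label{eq:hess}\\
\nabla^2u(U,N)&=\partial_U(N_y+\xi)+\dd y(AU),\notag\\
\nabla^2u(N,N)&=2\xi.\notag
\end{align}
Here the last line comes from the trace of the first and $\Delta u=0$. Define a bounded tangent field $W$ by $\ip{W,U}=\ip{\xi,\dd y(U)}$. For an orthonormal tangent frame $e_1,e_2$,
\[
\sum_i\ip{\partial_{e_i}\xi,\dd y(e_i)}=\Div_\Sigma W-2\ip{\xi,N_y}.
\]
Moreover, since $y$ is isometric with the same mean curvature as $x$,
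\[
\sum_i\ip{\partial_{e_i}N_y+\dd y(Ae_i),\dd y(e_i)}=-2+2=0.
\]
Together, these yield
\[
\tfrac12\partial_N|\nabla u|^2=\Div_\Sigma W-2\ip{\xi,N_y}+2\ip{\xi,N_y+\xi}=\Div_\Sigma W+2|\xi|^2.
\]
Now integrate $\frac12\Delta|\nabla u|^2=|\nabla^2u|^2$ against $\chi$ to get
\begin{equation}\label{eq:reilly}
\begin{split}
\int_\Omega\chi|\nabla^2u|^2+2\int_\Sigma\chi|\xi|^2
&=\int_\Sigma\ip{\nabla\chi,W}-\tfrac12\int_\Omega\ip{\nabla\chi,\nabla|\nabla u|^2}\\
&\leq C\varepsilon\int_\Sigma\chi,
\end{split}
\end{equation}
where we have used Lemma~\ref{lem:HK} to bound $\int_\Omega\chi$.

We need to move the first term onto $\Sigma$. The function $|\nabla^2u|^2$ has bounded gradient, so averaging over normal segments of length $s<\tau$ gives
\[
\int_\Sigma\chi|\nabla^2u|^2\leq\frac Cs\int_\Omega\chi|\nabla^2u|^2+Cs\int_\Sigma\chi.
\]
Take $s=\sqrt\varepsilon$. Then \eqref{eq:hopf}, \eqref{eq:hess} and \eqref{eq:reilly} show that
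\[
|e^{i\vartheta}-1|^2\int_\Sigma\chi a^2\leq C\sqrt\varepsilon\int_\Sigma\chi,
\]
for all small $\varepsilon$. By Lemma~\ref{lem:umb}, either $e^{i\vartheta}=1$ or $a\equiv0$. In both cases $\II_y=\II$, so that $y$ is congruent to $x$. In summary:

\begin{thm}\label{thm:rigid}
Let $\Sigma\subset\R^3$ be a complete, connected, embedded surface of constant mean curvature $H\neq0$ and bounded curvature. Then every isometric immersion of $\Sigma$ in $\R^3$ with constant mean curvature $\pm H$ is congruent to the inclusion.
\end{thm}

Note that the second immersion need be neither embedded nor proper.

\section{A period inequality}\label{sec:closed}

On a closed surface there is no need to average, and we can use both sides at once. We obtain an exact formula, valid for all embedded isothermic surfaces.

Let $\Sigma\subset\R^3$ be closed, connected, embedded and globally isothermic, with $Q$ and $\theta$ as in Section~\ref{sec:hol}. Let $\Omega_+$ be the side into which $N$ points and $\Omega_-$ the other. By Mayer--Vietoris, $H_1(\Sigma,\R)$ is the direct sum of the two Lagrangian subspaces of cycles that bound in $\Ob_-$ and in $\Ob_+$. Choose bases $\alpha_i$ of the first and $\beta_i$ of the second with $\alpha_i\cdot\beta_j=\delta_{ij}$.

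Set $T=JQ$, which is symmetric and trace-free. Extending by zero on $N$, we view it as a $3\times3$ matrix.

\begin{thm}\label{thm:period}
With these notations,
\[
\sum_iS\Bigl(\int_{\alpha_i}\theta,\int_{\beta_i}\theta\Bigr)
=-\frac1{4\pi}\int_\Sigma\int_\Sigma\frac{\ip{T(p),T(p')}}{|p-p'|}.
\]
The right side is strictly negative unless $q=0$.
\end{thm}

\begin{proof}
Holomorphicity of $q$ gives $\Div_\Sigma T=0$, while $[Q,A]=0$ gives $\ip{T,A}=0$. Together, these say that the matrix-valued measure $T\delta_\Sigma$ is divergence-free on $\R^3$. Its potential
\[
k(z)=\frac1{2\pi}\int_\Sigma\frac{T(p)}{|z-p|}
\]
is therefore symmetric, trace-free and divergence-free, with $\Delta k=-2T\delta_\Sigma$. It is continuous and is smooth up to $\Sigma$ from each side. Its normal derivatives satisfy $\partial_Nk^+-\partial_Nk^-=-2T$. Moreover,
\begin{equation}\label{eq:energy}
\int_\Sigma\ip{T,k}=\tfrac12\int_{\R^3}|\nabla k|^2,
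\end{equation}
which is positive unless $T=0$.

View $k$ as a variation of the flat metric. The variation of the Ricci tensor is $-\frac12\Delta k$, which vanishes off $\Sigma$. In dimension three the Ricci tensor determines the curvature so that, locally on $\Omega_\pm$, $k$ is the Lie derivative of the metric along a vector field $Z$. The Killing field
\[
z\mapsto Z(p)+\tfrac12\curl Z(p)\times(z-p)
\]
has, as a function of $p$, the differential
\[
\theta^\pm_p(U)(z)=\tfrac12k(p)U+\tfrac12\curl(kU)(p)\times(z-p),
\]
for constant $U$. This is the classical formula of Ces\`aro and Volterra. It involves only $k$ and so defines closed $\g$-valued $1$-forms $\theta^\pm$ on $\Ob_\pm$.

For $U$ tangent to $\Sigma$, the jump in $\frac12\curl(kU)$ is $-N\times TU=QU$. Hence, on $\Sigma$,
\[
\theta^+-\theta^-=\theta.
\]
Since $S$ is symmetric, $S(\theta^-\wedge\theta^-)=0$. For an orthonormal tangent frame with $e_2=Je_1$, we have $Te_1=-Qe_2$ and $Te_2=Qe_1$. Therefore
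\begin{align*}
S(\theta^+\wedge\theta^-)(e_1,e_2)&=S(\theta\wedge\theta^-)(e_1,e_2)\\
&=\tfrac12\ip{Qe_1,ke_2}-\tfrac12\ip{Qe_2,ke_1}=\tfrac12\ip{T,k}.
\end{align*}
On the other hand, $\theta^-$ has no periods on the $\alpha_i$ and $\theta^+$ has none on the $\beta_i$. So Riemann's bilinear relation reads
\[
\int_\Sigma S(\theta^+\wedge\theta^-)=\sum_iS\Bigl(\int_{\alpha_i}\theta^+,\int_{\beta_i}\theta^-\Bigr)=-\sum_iS\Bigl(\int_{\alpha_i}\theta,\int_{\beta_i}\theta\Bigr).
\]
Comparing the last two displays gives the formula, and \eqref{eq:energy} gives the sign.
\end{proof}

\begin{rem}
The energy \eqref{eq:energy} is, up to a constant factor, the second variation of mass at flat space, whose positivity goes back to Brill--Deser \cite{BD}. For a CMC surface in $\R^3$, the periods of $\theta$ are translations, on which $S$ vanishes. Theorem~\ref{thm:period} then forces $A_0=0$, which is Alexandrov's theorem.
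\end{rem}

\subsection{Application: CMC surfaces in the $3$-sphere}

For a CMC surface in $S^3$, flux and torque together make up the moment class $\mu\in H^1(\Sigma,\R)\otimes\mathfrak{so}(4)^*$. Take $q$ to be the Hopf differential and identify the conformal algebra $\mathfrak{so}(4,1)$ with its dual. Then \cite[Theorem~4.4]{BCHP} says that the cohomology class of the retraction form takes values in $\mathfrak{so}(4)$, and that an isomorphism $\mathfrak{so}(4)\cong\mathfrak{so}(4)^*$ carries it to $\mu$. So, on any cycle where $\mu$ vanishes, every $\eta_Y$ has zero period.

Now project stereographically from a point off $\Sigma$. By conformal invariance, we get a closed embedded globally isothermic surface in $\R^3$ with the same retraction form. If $\mu$ vanished on all the $\alpha_i$, or on all the $\beta_i$, then Theorem~\ref{thm:period} would give $q=0$. Hence:

\begin{thm}
Let $\Sigma\subset S^3$ be a closed, connected, embedded CMC surface, minimal or not, which is not a round sphere. For each of the two regions bounded by $\Sigma$, there is a cycle on $\Sigma$ which bounds in that region and on which the moment class is non-zero.
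\end{thm}

\end{document}
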